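\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[a4paper,margin=2cm]{geometry}
\newcommand{\din}{\delta_{in}}
\newcommand{\dout}{\delta_{out}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\omu}{\overline\mu}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\title{The distribution of eigenvalues in directed scale-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We study the complex eigenvalues of the adjacency matrix in the directed preferential attachment model of Bollob\'as, Borgs, Chayes and Riordan. First, we prove that their empirical distribution converges to a non-random, rotation invariant measure. Then we find the tail of this measure. Let the out-degrees and in-degrees have power law exponents $1+1/a$ and $1+1/b$. If $a+b>1$, the fraction of eigenvalues of modulus greater than $r$ is asymptotic to a constant times $r^{-2/(a+b-1)}$. If $a+b=1$, this fraction decreases exponentially. If $a+b<1$, it vanishes at a finite radius $R$, at the rate $\exp(-(\mathrm{const}+o(1))/\sqrt{R-r})$. The radius and all the constants are explicit.
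\end{abstract}

\section{Introduction}
Power laws in real networks were observed for eigenvalues as well as for degrees \cite{faloutsos}. For undirected graphs the connection between the two is understood: a star of degree $d$ produces an eigenvalue close to $\sqrt d$, see \cite{mihail}. For the preferential attachment rule of Barab\'asi and Albert \cite{barabasi}, the largest eigenvalues were found in \cite{flaxman}, and the limiting distribution of all eigenvalues was studied in \cite{bhamidi} and \cite{vu}.

The Web and many other networks are directed. The standard preferential attachment model for them is that of Bollob\'as, Borgs, Chayes and Riordan \cite{chayes}. Grechnikov \cite{grechnikov} described its degree sequence and the number of edges between vertices of given degrees. The latter has three different forms, according to whether a certain sum of two exponents is less than, equal to, or greater than one. These statistics are local, and they do not determine the spectrum. A directed star has only zero eigenvalues. A long directed path and a long directed cycle differ by one edge, but all eigenvalues of the first are zero and all eigenvalues of the second have modulus one.

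Because of this instability, limiting spectral laws for directed graphs of bounded average degree were obtained only recently. Sah, Sahasrabudhe and Sawhney \cite{sss} treated the directed Erd\H os--R\'enyi graph, and Coste and Zhu \cite{coste} found the outer radius of the limit. He and Huang \cite{he} treated random regular digraphs. Inhomogeneous random digraphs and matrices are studied in \cite{hazra} and \cite{han}; for predictions from physics, see \cite{metz} and \cite{baron}. We know of no earlier limit theorem of this kind for a directed preferential attachment graph with cycles.

We prove that the limit exists in the model of \cite{chayes} and determine when it obeys a power law. The three cases of \cite{grechnikov} turn out to be three phases of the spectrum.

\section{The model and formulation of results}
The parameters are $\alpha,\beta,\gamma\ge0$ with $\alpha+\beta+\gamma=1$, numbers $\din,\dout\ge0$, and a finite nonempty initial graph $G_0$, which has an edge if $\din\dout=0$. A \emph{random source} is an existing vertex chosen with probability proportional to its out-degree plus $\dout$. A \emph{random target} is chosen with probability proportional to its in-degree plus $\din$. Every step adds one edge.
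\begin{itemize}
\item An $\alpha$-step (probability $\alpha$) adds a new vertex and an edge from it to a random target.
\item A $\beta$-step (probability $\beta$) adds an edge from a random source to an independent random target.
\item A $\gamma$-step (probability $\gamma$) adds a new vertex and an edge to it from a random source.
\end{itemize}
Step $t$ creates edge number $t$, and $G_t$ is the graph after this step. Let $n=n(t)$ be its number of vertices and $A=A_t$ its adjacency matrix, so that $A_{uv}$ is the number of edges from $u$ to $v$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $A$, with algebraic multiplicities, and let $\mu_t$ put mass $1/n$ at each of them.

We assume that
\begin{equation}\label{assume}
0<\beta<1,\qquad \din>0\mbox{ if }\alpha>0,\qquad \dout>0\mbox{ if }\gamma>0.
\end{equation}
The last two conditions say that every new vertex can acquire edges in both directions. If $\beta=0$, all cycles lie in $G_0$ and only boundedly many eigenvalues are nonzero.

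\begin{theorem}\label{main1}
There is a non-random, rotation invariant probability measure $\mu$ on $\mathbb C$, not depending on $G_0$, such that $\mu_t\to\mu$ weakly in probability as $t\to\infty$.
\end{theorem}

Our second result describes $\omu(r)=\mu\{z:|z|>r\}$. Define
$$
\theta=\alpha+\gamma,\qquad a=\frac{1-\alpha}{1+\theta\dout},\qquad b=\frac{1-\gamma}{1+\theta\din},\qquad c=a+b.
$$
The numbers $a,b\in(0,1)$ are $\overline c_{out},\overline c_{in}$ of \cite{grechnikov}. The fractions of vertices with out-degree $d$ and with in-degree $d$ have orders $d^{-1-1/a}$ and $d^{-1-1/b}$. With $(x)_p=\Gamma(x+p)/\Gamma(x)$ and $(0)_p=0$, define also
$$
g=\frac{\alpha\din}{1+\theta\din},\quad h=\frac{\gamma\dout}{1+\theta\dout},\quad
\sigma_p=\frac{\alpha(1+\dout)_p(\din)_p+\gamma(\dout)_p(1+\din)_p}{(1+\theta\din)^p(1+\theta\dout)^p},\quad\sigma=\sigma_1.
$$

\begin{theorem}\label{main2}
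If $c>1$, then as $r\to\infty$
$$
\omu(r)\sim\frac{D^{c/(c-1)}}{\theta}\,r^{-2/(c-1)},\qquad D=\frac{\pi\sigma_{1/c}}{c\sin(\pi/c)}\left(\frac\beta{c-1}\right)^{1/c}.
$$
If $c=1$, then as $r\to\infty$
$$
-\ln\omu(r)\sim\frac{\pi r}{2\sqrt{\beta\sigma}}.
$$
If $c<1$, let $\Delta=\beta\sigma+(1-c)(g+h)$ and $R=\frac{\sqrt{\beta\sigma}+\sqrt\Delta}{1-c}$. Then $R>1$, $\omu(R)=0$, and as $r\uparrow R$
$$
-\ln\omu(r)\sim\frac{\pi R^{3/2}}{(4\beta\sigma\Delta)^{1/4}\sqrt{R-r}}.
$$
\end{theorem}

Thus both degree sequences always follow power laws, but the eigenvalues do so only when $a+b>1$. The in-degrees may have infinite variance while $\mu$ has compact support. The degree exponents $2.1$ and $2.7$ of the Web, to which the model is fitted in \cite{chayes}, give $c\approx1.5$ and an eigenvalue tail exponent close to $4$.

Note: these theorems concern positive fractions of the eigenvalues. We do not locate individual outliers, and $R$ is not claimed to be the limit of the spectral radius.

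Theorem \ref{main1} uses Girko's Hermitization \cite{around}, in which the difficulty is the small singular values of $A-z$. From \cite{sss} we take the idea of inserting vertices of large degree last while following a product of singular values. From \cite{he} we take Gaussian rational shifts $z$ and the arithmetic lower bound for determinants; bounds of this kind go back to L\"uck \cite{luck}. The proofs in \cite{sss} and \cite{he} also use expansion properties of homogeneous random graphs. We need none. The arithmetic bound forces approximate kernels to be weakly spread (Lemma \ref{spread}), and the polynomial degrees of old vertices make this weak spreading sufficient (Lemma \ref{step}).

\section{Local structure of the graph}
\subsection{Conditionally independent edges}
Number the vertices outside $G_0$ by $1,2,\dots$ in order of birth. Let $t_v$ be the step that creates $v$. The \emph{type} of $v$ is the type of this step, and the edge created with $v$ is its \emph{birth edge}. Given the types of all steps, take independent weights $\xi_v,\zeta_v$ such that $(1+\theta\dout)\xi_v$ and $(1+\theta\din)\zeta_v$ have standard gamma distributions. Their shapes are $1+\dout$ and $\din$ for type $\alpha$, and $\dout$ and $1+\din$ for type $\gamma$. By \eqref{assume}, all shapes that occur are positive. Fix $\eps_1\in(0,\frac12]$ smaller than all of them.

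The \emph{mark} of $v$ in $G_t$ consists of $x_v=t_v/t$, its type, $\xi_v$ and $\zeta_v$. We use the letters $u,v$ for marks too. Let $dv$ be the measure $dx\otimes(\alpha P_\alpha+\gamma P_\gamma)$ on marks, where $x\in(0,1]$ and $P_\alpha,P_\gamma$ are the two laws above. Its total mass is $\theta$. Writing $1_\alpha,1_\gamma$ for the indicators of the types, we have
$$
\int\xi\,dv=1-a,\quad\int\zeta\,dv=1-b,\quad\int\zeta1_\alpha\,dv=g,\quad\int\xi1_\gamma\,dv=h,\quad\int(\xi\zeta)^p\,dv=\sigma_p.
$$
For $v\in G_0$ put $t_v=\xi_v=\zeta_v=1$. The next lemma adapts the urn representation of \cite{berger}.

\begin{lemma}\label{urn}
The process can be constructed together with an environment, which includes the types and weights, so that all random sources and targets are independent given the environment. For almost every environment, the probabilities of choosing $v$ as a source and as a target at step $\ell>t_v$ are
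$$
(1+o(1))\,\xi_vt_v^{-a}\ell^{a-1}\qquad\mbox{and}\qquad(1+o(1))\,\zeta_vt_v^{-b}\ell^{b-1}
$$
as $v\to\infty$, uniformly in $\ell$. The factors $1+o(1)$ are bounded above for all vertices, and bounded away from zero outside $G_0$.
\end{lemma}
\begin{proof}
Given the types, the sequences of sources and of targets are independent, so we consider targets. Choose a target by asking ``$v$ or an older vertex?'', starting from the youngest vertex. The answers at $v$ are draws from a two-colour P\'olya urn, whose content changes only when this question is asked. It starts with $\din+1_\gamma(v)$ units for $v$ and $H_v=t_v+\din n(t_v)-\din-1_\gamma(v)$ units for the older vertices. One more urn chooses within $G_0$.

By de Finetti's theorem, the answers at $v$ are independent trials with a beta distributed success probability $B_v$. We may take $B_v=\zeta'_v/(\zeta'_v+\Gamma_v)$, where $\zeta'_v=(1+\theta\din)\zeta_v$ and the $\Gamma_v$ are independent gamma variables with shapes $H_v$. Include these variables and the limiting frequencies of the last urn in the environment. Then $v$ is chosen at step $\ell$ with probability $B_v\prod_{u>v,\,t_u<\ell}(1-B_u)$.

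By Chernoff bounds and the Borel--Cantelli lemma, almost surely $\zeta_v=O(\ln v)$, and both $\theta t_v/v$ and $\Gamma_v/((1+\theta\din)t_v)$ are $1+O(v^{-1/3})$. Hence $B_v\sim\zeta_v/t_v$ and $-\ln(1-B_v)=\theta\zeta_v/v+O(v^{-5/4})$. The series $\sum_v(\theta\zeta_v-1+b)/v$ has independent centred terms with summable variances, so it converges. Therefore $v^{1-b}\prod_{u\le v}(1-B_u)$ has a positive finite limit, and the lemma follows.
\end{proof}

\emph{From now on we fix a typical environment, and all probabilities are conditional on it.} The limits we find do not depend on it, so this is enough for both theorems. The letter $C$ denotes positive constants that may depend on the parameters and the environment and may change from line to line.

Put $N_v=(1+\xi_v+\zeta_v)/x_v$. By the laws of large numbers we may assume the following. The number of steps of each type up to $t$ is within $O(t^{2/3})$ of its mean; in particular $n\sim\theta t$. The counting measure of the marks, divided by $t$, converges weakly to $dv$. Finally,
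\begin{equation}\label{lln}
\sum_{v=1}^k(\xi_v^{-\eps_1}+\zeta_v^{-\eps_1})\le Ck\quad\mbox{for all }k,\qquad\qquad\sum_{v\in G_t}\ln^2N_v\le Ct.
\end{equation}

\subsection{The limit tree}
Define $\kappa=\kappa_\alpha+\kappa_\beta+\kappa_\gamma$, where square brackets denote indicators and
\begin{gather*}
\kappa_\alpha(u,v)=1_\alpha(u)[x_v<x_u]\,\zeta_vx_v^{-b}x_u^{b-1},\qquad
\kappa_\gamma(u,v)=1_\gamma(v)[x_u<x_v]\,\xi_ux_u^{-a}x_v^{a-1},\\
\kappa_\beta(u,v)=\beta\,\xi_ux_u^{-a}\,\zeta_vx_v^{-b}\int_{\max(x_u,x_v)}^1s^{c-2}\,ds.
\end{gather*}
Let $\mathcal T$ be the following directed tree with marked vertices and typed edges. The mark of the root has law $dv/\theta$. A vertex with mark $u$ receives, independently,
\begin{itemize}
\item new out-neighbours from Poisson processes of intensities $\kappa_\beta(u,v)\,dv$ and $\kappa_\gamma(u,v)\,dv$;
\item new in-neighbours from Poisson processes of intensities $\kappa_\beta(v,u)\,dv$ and $\kappa_\alpha(v,u)\,dv$;
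\item its birth edge, unless this is the edge to its parent. For type $\alpha$ it leads to a new vertex with law $\kappa_\alpha(u,v)\,dv$. For type $\gamma$ it comes from a new vertex with law $\kappa_\gamma(v,u)\,dv$.
\end{itemize}
Here an $\alpha$-edge is the birth edge of its source and a $\gamma$-edge is the birth edge of its target. All degrees are finite. Since $\iint\kappa\,du\,dv=\alpha+\beta+\gamma=1$, the root has mean total degree $2/\theta$.

\begin{lemma}\label{local}
For every fixed radius, the empirical distribution of the marked balls in $G_t$ (for the undirected distance) converges weakly in probability to the law of the ball in $\mathcal T$. Moreover, for some $\eps_0>0$ the event
$$\mathcal E=\{\mbox{every set of at most $\eps_0n$ vertices meets at most $n/4$ edges}\}$$
has probability tending to $1$.
\end{lemma}
\begin{proof}
Explore the ball around a uniform vertex, whose mark converges in law to $dv/\theta$. Consider a vertex with mark $u$ in a fixed compact set. By Lemma \ref{urn}, a later $\beta$- or $\gamma$-step $\ell=st$ chooses it as a source with probability $(1+o(1))t^{-1}\xi_ux_u^{-a}s^{a-1}$, independently for different steps. So the rescaled times of these steps, with the marks of the vertices they create, converge to a Poisson process. The $\gamma$-steps give the intensity $\kappa_\gamma$. The mark of a random target at step $st$ converges in law to
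$$[x_v<s]\,\zeta_vx_v^{-b}s^{b-1}\,dv.$$
This is a probability measure, so no mass escapes to $x=0$. It gives the intensity $\kappa_\beta$ and the law of a birth edge. The incoming edges are symmetric.

Up to an arbitrarily small probability, the exploration thus meets boundedly many vertices, all with marks in a compact set. The knowledge that an unused step avoids the processed vertices changes its other probabilities by a factor $1+O(1/t)$. The probability of meeting a vertex twice tends to zero. Induction on the number of processed vertices gives convergence in law to the ball in $\mathcal T$. The same exploration from two uniform vertices gives two independent balls, so Chebyshev's inequality gives convergence in probability.

The mean degree $2t/n$ of $G_t$ tends to the mean degree of the root of $\mathcal T$. Hence, for a large constant $d$, the degrees exceeding $d$ have sum at most $n/8$ with probability tending to $1$. Take $\eps_0=1/(8d)$.
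\end{proof}

\subsection{Singular values and a recurrent equation}
Write $s_1(X)\ge s_2(X)\ge\dots$ for the singular values of $X$. Since $A$ is a sum of $t$ matrix units,
\begin{equation}\label{nuclear}
\sum_j|\lambda_j|\le\sum_js_j(A)\le t,\qquad\sum_js_j(A-z)\le t+|z|n.
\end{equation}
For $\eta>0$ put $U_{t,\eta}(z)=\frac1{2n}\ln\det\left((A-z)^*(A-z)+\eta^2\right)$. This function is $\eta^{-1}$-Lipschitz in $z$. For any $n\times n$ matrix $X$, the Cauchy--Binet formula gives
\begin{equation}\label{binet}
\det(X^*X+\eta^2)=\sum_{|I|=|J|}\eta^{2(n-|I|)}\left|\det X[I,J]\right|^2,
\end{equation}
where $X[I,J]$ is the submatrix with rows $I$ and columns $J$. So the logarithm of \eqref{binet} is subharmonic in any complex parameter on which $X$ depends affinely.

A \emph{truncation} is specified by a set $\Omega$ of marks, obtained by restricting $x,\xi,\zeta$ to intervals with $x$ bounded away from zero, and by a set of edge types. We keep all vertices, but only the edges of these types with both marks in $\Omega$. Let $\mathcal T'$ be the truncated tree. Let $K$ be the operator $K\phi(u)=\int_\Omega\kappa'(u,v)\phi(v)\,dv$ on $\Omega$, where $\kappa'$ is the sum of the retained kernels. We write $\E_u$ for expectation given that the root has mark $u$.

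The recursion in the next lemma is standard, see \cite{bcc} and \cite{metz}. Its use for the radial distribution follows \cite{coste}.

\begin{lemma}\label{cavity}
{\rm(a)} The empirical distribution of the singular values of $A-z$ converges in probability to a non-random law $\nu_{|z|}$. Hence
$$U_{t,\eta}(z)\to U_\eta(|z|):=\frac12\int\ln(s^2+\eta^2)\,d\nu_{|z|}(s).$$
The limits are the same if the edges receive arbitrary complex weights of modulus one.

{\rm(b)} For every truncation and all $r,\eta>0$ there are functions $S,T\ge\eta$ of $\mathcal T'$, independent given the mark of the root, with the following properties. If
$$f=\frac{ST}{r^2+ST},\qquad\Phi(r,\eta)=\int_\Omega\E_uf\,du,$$
then
\begin{equation}\label{lower}
\theta\left(U_\eta(r)-\ln r\right)\ge\int_r^\infty\Phi(y,\eta)\,\frac{dy}y.
\end{equation}
The functions $m(u)=\E_uS$ and $m_2(u)=\E_uS^2$ on $\Omega$ satisfy $m_2=O_{\eta,\Omega}((1+\xi)^2)$ and
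\begin{equation}\label{moments}
\eta+K\left(\E_\bullet\frac S{r^2+ST}\right)\le m\le\eta+r^{-2}Km,\qquad m_2\le m^2+r^{-4}Km_2.
\end{equation}
The first inequality is an equality if only $\beta$-edges are kept. The same holds for $T$ with the transposed kernel.
\end{lemma}
\begin{proof}
Split each vertex $v$ into $v^+$ and $v^-$, join them by an edge of weight $-z$, and replace each edge $u\to v$ by $u^+v^-$. The Hermitian adjacency matrix $H$ of the resulting graph has eigenvalues $\pm s_j(A-z)$. Splitting a tree gives a tree, and on a tree all phases can be removed by a diagonal unitary conjugation.

We use the following fact \cite[Section 2]{bordenave}. The adjacency operator of a unimodular random graph, in particular of a local limit of finite graphs, is almost surely essentially self-adjoint on finitely supported vectors. This applies to the split versions of $\mathcal T$ and $\mathcal T'$. It persists after changing the weights of the edges $v^+v^-$ to $-|z|$ or deleting finitely many edges, since these perturbations are bounded.

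Pass to a subsequence along which the convergence in Lemma \ref{local} is almost sure, and couple the uniformly rooted graphs with the tree so that they agree on growing balls. After removing phases, the operators converge on finitely supported vectors, hence in the strong resolvent sense. The averaged resolvent entries at the root therefore converge. This proves (a), for the truncated graph as well; the logarithm is uniformly integrable by \eqref{nuclear}.

Denote the limit for the truncated graph by $U'_\eta$. Give the deleted edges a complex weight $w$. By subharmonicity, the value of $U_{t,\eta}$ at $w=0$ is at most its mean over $|w|=1$, so (a) gives $U'_\eta\le U_\eta$. Deleting the remaining edges in the same way gives $U'_\eta(r)\ge\ln r$.

Let $z=r$. The Schur complement formula shows that the block of $(H-i\eta)^{-1}$ at the two copies of the root $o$ of $\mathcal T'$ is
$$
\begin{pmatrix}-iS&-r\\-r&-iT\end{pmatrix}^{-1}=\frac1{r^2+ST}\begin{pmatrix}iT&-r\\-r&iS\end{pmatrix},
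$$
where
$$
S=\eta+\sum_{o\to v}\frac{S_v}{r^2+S_vT_v},\qquad T=\eta+\sum_{v\to o}\frac{T_v}{r^2+S_vT_v},
$$
and $S_v,T_v$ are the same quantities for the branch rooted at $v$. The two sums use different branches, so they are independent given the mark of $o$. In a finite graph, $\partial_rU_{t,\eta}$ is the average over $v$ of $-\mathrm{Re}\,(H-i\eta)^{-1}_{v^+v^-}$. Bounded convergence gives, for $r_1>r$,
$$
\left(U'_\eta(r)-\ln r\right)-\left(U'_\eta(r_1)-\ln r_1\right)=\int_r^{r_1}\E f(y,\eta)\,\frac{dy}y.
$$
This implies \eqref{lower}.

Consider an out-neighbour of $o$ with mark $v$. The pair $(S_v,T_v)$ has the law of $(S,T)$ under $\E_v$, unless $o\to v$ is the birth edge of $v$. In that case the birth term is missing from $T_v$, which can only increase the summand in $S$. Every summand is at most $\min(S_v/r^2,1/\eta)$. Taking expectations gives the bounds on $m$ and the a priori bound on $m_2$. The variance of a Poisson sum is the expected sum of the squares, and the variance of the independent birth term is at most its second moment. This gives the last inequality.
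\end{proof}

Define
$$U(r)=\lim_{\eta\downarrow0}U_\eta(r)=\int\ln s\,d\nu_r(s),\qquad F(r)=U(r)-\ln r\ge0.$$
Each $U_\eta(|z|)$ is subharmonic, so $U_\eta$ is convex in $\ln r$. The finite limit $U$ is then convex in $\ln r$, and hence continuous on $(0,\infty)$.

\section{Convergence of the eigenvalue distribution}
Let $\mathcal Z$ be the countable dense set of non-real points of $\mathbb Q(i)\setminus\mathbb Z[i]$. Fix $z\in\mathcal Z$ and put $M=A-z$. In this section constants may depend on $z$.

\begin{lemma}\label{arith}
Let $B$ be $M[J,J]$ or its transpose, for any set $J$ of vertices. Then $|\det B|\ge C^{-|J|}$, and the $k$th smallest singular value of $B$ is at least $e^{-Cn/k}$.
\end{lemma}
\begin{proof}
The number $z$ is not an algebraic integer, so $\det B\ne0$. If $d$ is a positive integer with $dz\in\mathbb Z[i]$, then $d^{|J|}\det B\in\mathbb Z[i]$. This proves the first bound. If the $k$th smallest singular value is $s<1$, then $|\det B|\le s^k\exp\sum_js_j(B)\le s^ke^{Cn}$, as in \eqref{nuclear}.
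\end{proof}

Put $\eps_2=\min(a,b)/(4+2/\eps_1)\le\frac18$ and
$$\vartheta_k=(k/n)^{\eps_2},\qquad\tau_k=\exp\left(-(n/k)^{1-\eps_2/2}\right).$$
Let $Q$ be a matrix with $k$ orthonormal columns and with rows $y_j\in\mathbb C^k$, $j\in J$. Call $Q$ \emph{spread} if, for every $w\in\mathbb C^k$, more than $\vartheta_kn$ rows satisfy $\|y_j-w\|>2\tau_k$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm of a matrix.

\begin{lemma}\label{spread}
There is $\delta_0>0$ such that the following holds on $\mathcal E$. Let $1\le k\le\delta_0n$ and $|J|\ge n-k$, and let $B$ be $M[J,J]$ or its transpose. If $\|BQ\|\le\tau_k$, then $Q$ is spread.
\end{lemma}
\begin{proof}
Write $\tau=\tau_k$, $\vartheta=\vartheta_k$. Suppose that the set $I=\{j:\|y_j-w\|>2\tau\}$ has at most $\vartheta n$ elements. For small $\delta_0$ we have $\vartheta\le\min(\eps_0,0.1)$ and $|J|\ge0.9n$. At most $n/4$ vertices outside $I$ have a neighbour in $I$, and at most $0.1n$ vertices have degree greater than $20t/n$. So some $u\in J\setminus I$ has bounded degree and no neighbour in $I$. Row $u$ of $BQ$ equals $(d-z)w+O(\tau)$ for an integer $d$. As $z$ is not real, $\|w\|\le C\tau$. Hence
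$$\|y_j\|\le C\tau\qquad(j\in J\setminus I).$$

Divide row $j$ of $B[I,I]$ by $1+|z|+\deg j$ and call the result $B_1$. Let $B_2$ be the direct sum of $B_1$ and the identity on $J\setminus I$. For $j\in I$ we have $\sum_{l\in I}B_{jl}y_l=(BQ)_j-\sum_{l\notin I}B_{jl}y_l$. Thus every row of $B_2Q$ has norm at most $C\tau$. The sum of squares of the $k$ smallest singular values of $B_2$ is at most $\|B_2Q\|_2^2\le C\tau^2n$, so their product is at most $(C\tau^2n/k)^{k/2}$. The product of the singular values exceeding one is at most $\exp\|B_1\|_2^2\le e^{|I|}$.

On the other hand, the inequality of arithmetic and geometric means gives $\prod_{j\in I}(1+|z|+\deg j)\le(Cn/|I|)^{|I|}$. With Lemma \ref{arith}, this yields $|\det B_2|\ge(\vartheta/C)^{\vartheta n}$, which is also true for empty $I$. Comparing the two bounds,
$$
(n/k)^{1-\eps_2/2}\le\tfrac12\ln(Cn/k)+(n/k)^{1-\eps_2}\ln(C/\vartheta).
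$$
This is false when $n/k$ is large.
\end{proof}

Let $P_j(X)=s_1(X)\cdots s_j(X)$. Suppose that $X'$ is obtained from $X$ by appending a row. Let $V$ be the orthogonal complement of the first $j$ right singular vectors $v_1,\dots,v_j$ of $X$. Then
\begin{equation}\label{append}
P_{j+1}(X')\ge P_j(X)\,\|X'|_V\|.
\end{equation}
Indeed, let $u_1,\dots,u_j$ be the corresponding left singular vectors, extended by zero, and let $v\in V$ be a unit vector with $X'v\ne0$. In the orthonormal systems $v_1,\dots,v_j,v$ and $u_1,\dots,u_j,X'v/\|X'v\|$, the compression of $X'$ is triangular with diagonal $s_1(X),\dots,s_j(X),\|X'v\|$.

Let $J_k$ be the set of all vertices except $1,\dots,k$, and let $M_k=M[J_k,J_k]$. We pass from $M_k$ to $M_{k-1}$ in two moves. First append column $k$, and apply \eqref{append} to the transposes with $j=n-2k$. Then append row $k$ to $M[J_k,J_{k-1}]$, and apply \eqref{append} with $j=n-2k+1$. In both moves $\dim V=k$, and we choose $V$ as a function of the matrix before the move. Denote the two values of $\|X'|_V\|$ by $Z_k'$ and $Z_k$. Then
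\begin{equation}\label{chain}
P_{n-2(k-1)}(M_{k-1})\ge Z_kZ_k'\,P_{n-2k}(M_k).
\end{equation}

\begin{lemma}\label{step}
There is $\eps_3>0$ such that, for every sufficiently small $\delta>0$ and all large $t$,
$$\E\left([\mathcal E]\sum_{k\le\delta n}\left(\ln^+\frac1{Z_k}+\ln^+\frac1{Z_k'}\right)\right)\le C\delta^{\eps_3}n.$$
\end{lemma}
\begin{proof}
Consider the row move. Let the columns of $Q$ be an orthonormal basis of $V$, so $Z_k=\|M_{k-1}Q\|$. By Lemma \ref{arith}, always $Z_k\ge e^{-Cn/k}$. By Lemma \ref{spread}, the event $\mathcal E\cap\{Z_k\le\tau_k\}$ implies that
\begin{equation}\label{bad}
Q\mbox{ is spread}\qquad\mbox{and}\qquad\Big\|\sum_jM_{kj}y_j\Big\|\le\tau_k,
\end{equation}
where $y_j=0$ for $j\notin J_{k-1}$. We bound the probability of \eqref{bad}.

Call the last $\lfloor\vartheta_kn/2\rfloor$ steps \emph{late}, and call a late $\beta$-step \emph{free} if its source is $k$. Condition on all sources, and on the targets of all steps that are not free. This determines $M[J_k,J_{k-1}]$ and hence $Q$. The sum in \eqref{bad} is a fixed vector plus $\sum y_{Y_\ell}$, where the $Y_\ell$ are the independent targets of the free steps.

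A set of more than $\vartheta_kn$ vertices contains at least $\vartheta_kn/3$ vertices outside $G_0$ that are born before the late steps. By \eqref{lln} and Jensen's inequality, their weights $\zeta$ have sum at least $\vartheta_k^{1+1/\eps_1}n/C$. By Lemma \ref{urn}, each $Y_\ell$ falls in such a set with probability at least
$$\pi_k=\vartheta_k^{1+1/\eps_1}/C.$$
Generate each $Y_\ell$ by sampling two independent candidates and tossing a fair coin. Let $N$ be the number of pairs of candidates whose rows are more than $2\tau_k$ apart. If $Q$ is spread, the pairs have this property independently, each with probability at least $\pi_k$.

Kleitman's theorem \cite{kleitman} states that if $N$ vectors in a Euclidean space have norms greater than $d$, then a set of diameter $d$ contains at most $\binom N{\lfloor N/2\rfloor}$ of their $2^N$ subset sums. So, given the candidates, \eqref{bad} has probability at most $(N+1)^{-1/2}$.

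Since $\vartheta_kn\ge n^{7/8}$, there are at least $\vartheta_kn/C$ late $\beta$-steps. They are free independently, each with probability at least $\xi_k(n/k)^a/(Cn)$. The expected number of free steps, multiplied by $\pi_k$, is therefore at least
$$\Lambda:=\xi_k(n/k)^{a/2}/C,$$
by the choice of $\eps_2$. It follows that
$$
\E\frac{[Q\mbox{ is spread}]}{N+1}=\int_0^1\E\left([Q\mbox{ is spread}]\,x^N\right)dx\le\int_0^1e^{-\Lambda(1-x)}dx\le\frac1\Lambda.
$$
Thus \eqref{bad} has probability at most $\min(1,\Lambda^{-1/2})\le\Lambda^{-\eps_1}$, and
$$
\E\left([\mathcal E]\ln^+\frac1{Z_k}\right)\le(n/k)^{1-\eps_2/2}+C\xi_k^{-\eps_1}(n/k)^{1-a\eps_1/2}.
$$
Summation by parts and \eqref{lln} give the required bound for $Z_k$.

For the column move, $Z_k'\ge\|M_k^\top Q\|$, so Lemmas \ref{arith} and \ref{spread} apply with $B=M_k^\top$. The rest is the same with sources and targets exchanged.
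\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $k_0=\lfloor\delta n\rfloor$. For $j\le n-2k_0$, interlacing gives $s_j(M_{k_0})\ge s_{j+2k_0}(M)$, and Lemma \ref{arith} gives $s_j(M_{k_0})\ge\eta_\delta:=e^{-C/\delta}$. By \eqref{nuclear} and concavity, $\sum_{j\le2k_0}\ln^+s_j(M)\le Cn\delta\ln(1/\delta)$. Iterating \eqref{chain} from $k_0$ down to $1$, we obtain
$$
\frac1n\ln|\det M|\ge\frac1n\sum_{j=1}^n\ln\max(s_j(M),\eta_\delta)-C\delta\ln\frac1\delta-\frac1n\sum_{k\le k_0}\left(\ln^+\frac1{Z_k}+\ln^+\frac1{Z_k'}\right).
$$
By Lemma \ref{cavity}, the first term converges in probability to a number that is at least $U(|z|)$. Apply Lemma \ref{step} and Markov's inequality, and let $\delta\to0$. In the other direction, $\frac1n\ln|\det M|\le U_{t,\eta}(z)$ for every $\eta$. Hence
\begin{equation}\label{potential}
\int\ln|z-\lambda|\,d\mu_t(\lambda)\to U(|z|)\quad\mbox{in probability, for every }z\in\mathcal Z.
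\end{equation}

Every subsequence has a further subsequence along which, almost surely, \eqref{potential} holds and $U_{t,\eta}(z)\to U_\eta(|z|)$ for all $z\in\mathcal Z$ and all rational $\eta>0$. The latter extends to all $z$ by the Lipschitz bound. By \eqref{nuclear}, the measures $\mu_t$ have bounded first moments. Let $\mu$ be any weak limit point along this subsequence, and put $W(z)=\int\ln|z-\lambda|\,d\mu(\lambda)$.

Upper semicontinuity of the logarithm gives $W(z)\ge U(|z|)$ on $\mathcal Z$. Since $W$ is upper semicontinuous and $U$ is continuous, this holds for all $z\ne0$. Conversely, averaging over the circle of radius $\eta^2$ around $z$ gives
$$
W(z)\le\lim\int\ln\max(|z-\lambda|,\eta^2)\,d\mu_t(\lambda)\le U_\eta(|z|)+\eta.
$$
Therefore $W(z)=U(|z|)$ for $z\ne0$. A measure is determined by its logarithmic potential, so all limit points coincide with one rotation invariant measure that depends only on the law of $\mathcal T$.
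\end{proof}

Note: the equality $W(z)=U(|z|)$ says that $\mu$ is the Brown measure, in the sense of \cite{haagerup}, of the adjacency operator of $\mathcal T$.

\section{Number of eigenvalues outside a disc}
By rotation invariance, $U(r)=\int\ln\max(r,|\lambda|)\,d\mu(\lambda)$, that is,
\begin{equation}\label{tail}
F(r)=\int_r^\infty\omu(y)\,\frac{dy}y.
\end{equation}
We estimate $F$ from below by Lemma \ref{cavity} and from above by a permanent.

\subsection{A bound by a permanent}
Let $K_t=\E A$, and let $\mathbf J$ be the $n\times n$ matrix with all entries $1/n$. Averaging over random phases, as below, is the device of Godsil and Gutman \cite{godsil}.

\begin{lemma}\label{perm}
For all fixed $r,\vartheta>0$,
$$2\theta F(r)\le\liminf_{t\to\infty}\frac1t\ln\per\left(I+r^{-2}(K_t+\vartheta\mathbf J)\right).$$
\end{lemma}
\begin{proof}
Give the edges independent uniform phases, and let $\widetilde A$ be the resulting matrix. Expand a minor of $\widetilde A-r$ by choosing, in every row, an edge or the diagonal term $-r$. Different terms use different sets of edges, so they are orthogonal. Thus the mean square of the minor, over the phases, is the corresponding subpermanent of $A+r^2I$. Each of its terms uses distinct steps, and the steps are independent. So its expectation is at most the same subpermanent of $X=K_t+r^2I$.

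Let $p_j$ be the sum of all subpermanents of $X$ of order $n-j$. By \eqref{binet},
$$\E\det\left((\widetilde A-r)^*(\widetilde A-r)+\eta^2\right)\le\sum_j\eta^{2j}p_j\le e^{n\eta^2/\vartheta}\sum_jj!\left(\frac\vartheta n\right)^jp_j=e^{n\eta^2/\vartheta}\per(X+\vartheta\mathbf J).$$
Here we used $y^j\le e^yj!$ with $y=n\eta^2/\vartheta$. Apply Markov's inequality and Lemma \ref{cavity}(a), and let $\eta\to0$.
\end{proof}

\subsection{The power law}
\begin{lemma}\label{power}
If $c>1$, then $2\theta F(r)\sim(c-1)D^{c/(c-1)}r^{-2/(c-1)}$ as $r\to\infty$.
\end{lemma}
\begin{proof}
We use the integrals
$$\int_0^\infty\frac{dx}{1+x^c}=\frac\pi{c\sin(\pi/c)},\qquad\int_0^\infty\ln(1+x^{-c})\,dx=\frac\pi{\sin(\pi/c)}.$$

\emph{Upper bound.} Fix $\eps>0$. The sum of $\ell^{c-2}$ over the $\beta$-steps up to $t$ is asymptotic to $\beta t^{c-1}/(c-1)$. So Lemma \ref{urn} gives, for large $t$,
$$
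(K_t+\mathbf J)_{uv}\le\frac{X_uY_v}t,\qquad X_u=\frac{(1+\eps)\beta}{c-1}\left(\xi_ux_u^{-a}+Cx_u^{b-1}\right),\quad Y_v=\zeta_vx_v^{-b}+Cx_v^{a-1},
$$
after $X$ and $Y$ are multiplied by a constant at a bounded number of old vertices. The terms containing $C$ cover the birth edges and $\mathbf J$. The permanent in Lemma \ref{perm}, with $\vartheta=1$, is thus at most
$$
\sum_J|J|!\prod_{v\in J}\frac{X_vY_v}{tr^2}=t\int_0^\infty e^{t(\Psi_t(q/r^2)-q)}dq,\qquad\Psi_t(y)=\frac1t\sum_v\ln(1+yX_vY_v).
$$
Since $X_vY_v\le CN_v^2$, \eqref{lln} shows that $\Psi_t(y)\to\Psi(y)=\int\ln(1+yX_vY_v)\,dv$. The convergence is locally uniform by monotonicity, and $\Psi_t(y)\le C+C\ln^+y$. Therefore
$$2\theta F(r)\le\sup_{q\ge0}\left(\Psi(q/r^2)-q\right).$$
We have $X_vY_v=\frac{(1+\eps)\beta}{c-1}x^{-c}(\xi+Cx^{c-1})(\zeta+Cx^{c-1})$. The substitution $x=y^{1/c}\hat x$ gives $\Psi(y)\le Cy^{1/c}$ for all $y$. By dominated convergence it also gives $\Psi(y)\sim cD((1+\eps)y)^{1/c}$ as $y\to0$. The first estimate restricts the supremum to $q=O(r^{-2/(c-1)})$, where the second applies. Finally,
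$$\max_q\left(cD(q/r^2)^{1/c}-q\right)=(c-1)D^{c/(c-1)}r^{-2/(c-1)}.$$

\emph{Lower bound.} Put $e_r=r^{-2/(c-1)}$, $x=e_r\hat x$ and $dv=e_r\,d\hat v$. Keep only the $\beta$-edges within the set $\Omega$ where $\hat x,\xi,\zeta\in[1/B,B]$. Uniformly on $\Omega$, as $r\to\infty$,
$$
\kappa_\beta(u,v)\,dv=(1+o(1))\,r^2\phi(u)\psi(v)\,d\hat v,\qquad\phi=\frac\beta{c-1}\xi\hat x^{-a},\quad\psi=\zeta\hat x^{-b}.
$$
Integrals below are over $\Omega$ with respect to $d\hat v$, and constants may depend on $B$. Fix $y_0>1$, and take $B$ so large that $\int\phi\psi>y_0$. This is possible because $c>1$. For $y\in[1,y_0]$ define $q_B(y)>0$ by
\begin{equation}\label{qB}
\int\frac{\phi\psi}{y+q_B(y)\phi\psi}=1.
\end{equation}
We claim that $\Phi(r\sqrt y,\eta)/e_r\to q_B(y)$, uniformly in $y\in[1,y_0]$ and $\eta\in(0,1]$. It is enough to consider a sequence with $r\to\infty$ along which $y$ converges.

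Take $S,T$ at radius $r\sqrt y$, and put $\hat S=S/r$, $\hat T=T/r$, $\hat\eta=\eta/r\to0$. The equality in \eqref{moments} gives
$$
\E_u\hat S=(1+o(1))(\hat\eta+S_0\phi(u)),\qquad S_0=\int\psi\,\E_v\frac{\hat S}{y+\hat S\hat T}.
$$
Likewise $\E_u\hat T=(1+o(1))(\hat\eta+T_0\psi(u))$, with the symmetric definition of $T_0$. In particular $\sup m\le C\inf m$. The last inequality in \eqref{moments} gives $m_2-m^2\le Cr^{-2}\sup m_2$. Hence $\hat S/\E_u\hat S\to1$ in $L^2$, uniformly in $u$, and the same holds for $\hat T$. Consequently
$$
\E_u\frac{\hat S}{y+\hat S\hat T}=\E_u\hat S\left(\frac1{y+\E_u\hat S\,\E_u\hat T}+o(1)\right),\qquad
\E_uf=\frac{\E_u\hat S\,\E_u\hat T}{y+\E_u\hat S\,\E_u\hat T}+o(1).
$$
Pass to a subsequence along which
$$\frac{\hat\eta}{\hat\eta+S_0}\to\epsilon,\qquad\frac{\hat\eta}{\hat\eta+T_0}\to\epsilon',\qquad(\hat\eta+S_0)(\hat\eta+T_0)\to q\in[0,\infty].$$
Let $\Pi=\left(y+q(\epsilon+(1-\epsilon)\phi)(\epsilon'+(1-\epsilon')\psi)\right)^{-1}$ and $\Lambda=\int\phi\psi\Pi$. The definitions of $S_0$ and $T_0$ become
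$$
(1-\epsilon)(1-\Lambda)=\epsilon\int\psi\Pi,\qquad(1-\epsilon')(1-\Lambda)=\epsilon'\int\phi\Pi.
$$
If $\Lambda<1$, these equations force $\epsilon,\epsilon'>0$. Then $q=0$, since $\hat\eta\to0$, and $\Lambda=y^{-1}\int\phi\psi>1$, a contradiction. So $\Lambda\ge1$ and $\Pi>0$. The equations now force $\epsilon=\epsilon'=0$ and $\Lambda=1$. Hence $q=q_B(y)$ and $\int\E_vf\to q\Lambda=q$. This proves the claim.

By \eqref{lower},
$$\liminf_{r\to\infty}\frac{2\theta F(r)}{e_r}\ge\int_1^{y_0}q_B(y)\,\frac{dy}y.$$
As $B\to\infty$, the integral $\int\phi\psi/(y+q\phi\psi)$ increases to $Dq^{1/c-1}y^{-1/c}$. So the solution of \eqref{qB} increases to $D^{c/(c-1)}y^{-1/(c-1)}$. Let $B\to\infty$ and then $y_0\to\infty$.
\end{proof}

\subsection{The exponential tail and the edge}
Now let $c\le1$, and put $R=\infty$ if $c=1$. We find the birth time at which the truncated operator $K$ has a prescribed eigenvalue $\rho$. Truncation by birth time and oscillating eigenfunctions are used in the same spirit for giant components in \cite{bjr} and \cite{riordan}.

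For $\rho<R^2$ sufficiently close to $R^2$ (sufficiently large, if $c=1$), define
$$
w=\frac12\left(1-c-\frac{g+h}\rho\right),\quad k=\sqrt{\frac{\beta\sigma}\rho},\quad\omega=\sqrt{k^2-w^2},\quad L=L(\rho)=\frac1\omega\arccos\left(-\frac wk\right).
$$
If $c=1$, then $w/k\to0$. If $c<1$, then $2\rho(w-k)=P(\sqrt\rho)$, where
$$P(r)=(1-c)r^2-2\sqrt{\beta\sigma}\,r-g-h.$$
The positive root of $P$ is $R$, and $P'(R)=2\sqrt\Delta$. Thus $w/k\uparrow1$ and $\omega^2\sim2\sqrt{\beta\sigma\Delta}\,(R-\sqrt\rho)/R^3$. In both cases $\omega L\asymp1$, $\omega L<\pi$, $1/(CL)\le k\le C$, and as $r\uparrow R$
\begin{equation}\label{Lasymp}
L(r^2)\sim\frac{\pi r}{2\sqrt{\beta\sigma}}\quad(c=1),\qquad\qquad L(r^2)\sim\frac{\pi R^{3/2}}{(4\beta\sigma\Delta)^{1/4}\sqrt{R-r}}\quad(c<1).
\end{equation}
A direct calculation gives
$$1-c-g-h=-\frac\beta\theta\left(\frac\gamma{1+\theta\din}+\frac\alpha{1+\theta\dout}\right)<0.$$
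So $P(1)<0$ and $R>1$.

Let $p=a+h/\rho+w$, so that $1-p=b+g/\rho+w$. Use the truncation $\Omega=\{x\ge e^{-L}\}$ with all edge types, and define the nonnegative functions
\begin{align*}
\phi&=x^{-p}\left(\xi\sin\left(\omega\ln\tfrac1x\right)+1_\alpha\tfrac k\beta\sin(\omega(L+\ln x))\right),\\
\chi&=x^{p-1}\left(\zeta\sin\left(\omega\ln\tfrac1x\right)+1_\gamma\tfrac k\beta\sin(\omega(L+\ln x))\right),\qquad\chi_0=x^{p-1}(\zeta+1_\gamma).
\end{align*}
The constants $C$ below do not depend on $\rho$, $r$ or $\eta$.

\begin{lemma}\label{eigen}
We have $K\phi=\rho\phi$ and $K^\top\chi=\rho\chi$. On $\Omega$,
\begin{equation}\label{kernel}
\kappa(u,v)\le CL(1+\xi_u)x_u^{-p}\chi_0(v).
\end{equation}
\end{lemma}
\begin{proof}
Write $\phi=\xi\phi_1(x)+1_\alpha\phi_2(x)$. By the definition of $\kappa$,
$$K\phi=\xi x^{-a}I_1(x)+1_\alpha x^{b-1}I_2(x),$$
$$
I_2(x)=\int_{e^{-L}}^xs^{-b}(\sigma\phi_1+g\phi_2)\,ds,\qquad I_1(x)=\int_x^1\left(\beta s^{c-2}I_2(s)+hs^{a-1}\phi_1\right)ds.
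$$
Using $k\cos\omega L=-w$ and $k\sin\omega L=\omega$, one checks that
$$
x\phi_2'=\left(b-1+\frac g\rho\right)\phi_2+\frac\sigma\rho\phi_1,\qquad x\phi_1'=-\left(a+\frac h\rho\right)\phi_1-\beta\phi_2,\qquad\phi_2(e^{-L})=\phi_1(1)=0.
$$
Hence $I_2=\rho x^{1-b}\phi_2$ and $I_1=\rho x^a\phi_1$, that is, $K\phi=\rho\phi$. Reversing all edges exchanges $a$ with $b$ and $g$ with $h$, preserves $w,k,\omega,L$, and gives the equation for $\chi$.

If $c<1$, then $p>a$ and $1-p>b$. If $c=1$, then $p-a$ and $1-p-b$ are $O(L^{-2})$. In both cases, for $e^{-L}\le x\le s\le1$,
$$(s/x)^a\le C(s/x)^p,\qquad(s/x)^b\le C(s/x)^{1-p}.$$
Substitute this in the three kernels. In $\kappa_\beta$ there remains $\int ds/s\le L$.
\end{proof}

\begin{lemma}\label{edgeup}
If $r^2\ge(1+L^{-3})\rho$, then $F(r)\le CLe^{-L}$.
\end{lemma}
\begin{proof}
Call a mark \emph{good} if
$$e^{1-L}\le x\le1-e^{-L},\qquad e^{-L/\eps_1}\le\xi\le L^2,\qquad\zeta\le L^2.$$
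The other marks are \emph{bad} and have total measure at most $Ce^{-L}$. On good marks, $\phi$, $1/\phi$ and $N_v$ are at most $e^{CL}$. Redefine $\phi=1$ on bad marks.

Let $\vartheta=e^{-C_1L}$, where $C_1$ is a large constant. Put $y_v=1$ for good vertices and $y_v=\vartheta/N_v$ for bad ones, and let
$$W_{uv}=r^{-2}y_uy_v(K_t+\vartheta\mathbf J)_{uv}.$$
Lemma \ref{urn} gives $t(K_t)_{uv}\le CN_uN_v$ for all vertices, and $t(K_t)_{uv}=\kappa(u,v)+o(1)$ uniformly for good ones. On good marks $\kappa$ is bounded, and uniformly continuous on each side of $x_u=x_v$. So sums over good $v$ converge to integrals uniformly in good $u$. By Lemma \ref{eigen}, as $t\to\infty$,
$$(W\phi)(u)\le\frac\rho{r^2}\phi(u)+\vartheta e^{CL}+o(1)\qquad\mbox{for all }u,$$
where $C$ does not depend on $C_1$. Choose $C_1$ so that $W\phi\le(1-L^{-3}/4)\phi$ for large $t$.

The entries of $W$ are $O_L(1/t)$, so $\tr W^j=O_L\left((1-L^{-3}/4)^j\right)$. The permanent of $I+W$ is a sum over collections of disjoint cycles. Dropping disjointness,
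$$\per(I+W)\le\exp\sum_{j\ge1}\tr W^j=O_L(1).$$
Since $y_v\le1$, the permanent in Lemma \ref{perm} is at most $\per(I+W)\prod_vy_v^{-2}$. By \eqref{lln},
$$\theta F(r)\le\int_{\rm bad}(C_1L+\ln N_v)\,dv\le CLe^{-L},$$
where the last step uses the exponential tail of $\ln N_v$.
\end{proof}

\begin{lemma}\label{edgelow}
If $r^2\le(1-2L^{-3})\rho$, then $F(r)\ge L^{-C}e^{-L}$.
\end{lemma}
\begin{proof}
By \eqref{lower}, it is enough to prove $\Phi(r,\eta)\ge L^{-C}e^{-L}$ for all $\eta>0$ when $1-2L^{-3}\le r^2/\rho\le1-L^{-3}$. As $R>1$, we then have $r>1$ and $\rho/r^4\le1-1/C$. Write $\langle\cdot,\cdot\rangle$ for the scalar product in $L^2(\Omega,dv)$.

Since $S/(r^2+ST)=r^{-2}S(1-f)$, pairing the first and last inequalities of \eqref{moments} with $\chi$ gives
$$
\langle\chi,\E_\bullet(Sf)\rangle\ge\left(1-\frac{r^2}\rho\right)\langle\chi,m\rangle,\qquad\langle\chi,m_2\rangle\le C\langle\chi,m^2\rangle.
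$$
All these integrals are finite by Lemma \ref{cavity}. The Cauchy--Schwarz inequality and $f^2\le f$ yield
\begin{equation}\label{cs}
\langle\chi,\E_\bullet f\rangle\ge\frac{\langle\chi,m\rangle^2}{CL^6\langle\chi,m^2\rangle}.
\end{equation}

Let $\overline m=\langle\chi_0,m\rangle$. Then $\overline m\ge\eta/C$, so \eqref{moments} and \eqref{kernel} give
\begin{equation}\label{harnack}
m\le CL\,\overline m\,(1+\xi)x^{-p}.
\end{equation}
As $\chi\le C\chi_0$, it follows that $\langle\chi,m^2\rangle\le CL^3\overline m^2e^{pL}$.

By \eqref{harnack}, the marks with $\ln x$ within distance $d$ of $0$ or of $-L$ contribute at most $CLd\,\overline m$ to $\overline m$. Choose $d\asymp1/L$ so that this is at most $\overline m/2$. On the remaining marks both sines in $\chi$ are at least $1/(CL^2)$, so $\chi\ge\chi_0/(CL^3)$ there. Hence $\langle\chi,m\rangle\ge\overline m/(CL^3)$, and \eqref{cs} gives
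$$\langle\chi,\E_\bullet f\rangle\ge L^{-C}e^{-pL}.$$
Finally, $\chi\le C(1+\zeta)e^{(1-p)L}$. Treating the marks with $\zeta>L^2$ separately, we get
$$\langle\chi,\E_\bullet f\rangle\le Ce^{(1-p)L}\left(L^2\Phi(r,\eta)+e^{-L^2/C}\right).$$
The last two inequalities prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By \eqref{tail} and the monotonicity of $\omu$,
\begin{equation}\label{diff}
\omu(r')\ln\frac{r'}r\le F(r)-F(r')\le\omu(r)\ln\frac{r'}r\qquad(r<r').
\end{equation}
Let $c>1$. Take $r'=(1+\eps)r$, apply Lemma \ref{power}, and let $r\to\infty$ and then $\eps\to0$. This gives $\omu(r)\sim\frac2{c-1}F(r)$, which is the first assertion.

Let $c\le1$ and $r\uparrow R$. By \eqref{Lasymp}, multiplying $r$ by $1+O(L(r^2)^{-3})$ multiplies $L(r^2)$ by $1+o(1)$. Apply Lemmas \ref{edgeup} and \ref{edgelow} with $\rho=r^2(1\mp3L(r^2)^{-3})$ to obtain
$$-\ln F(r)\sim L(r^2).$$
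The left inequality of \eqref{diff}, for the radii $r(1-L(r^2)^{-3})$ and $r$, gives $\omu(r)\le e^{-(1+o(1))L(r^2)}$. For the opposite bound take $r'=2r$ if $c=1$, and $r'=R-(R-r)/4$ if $c<1$. Then $L(r'^2)\sim2L(r^2)$, so $F(r')=o(F(r))$, and the right inequality gives $\omu(r)\ge F(r)/C$. Thus $-\ln\omu(r)\sim L(r^2)$, and \eqref{Lasymp} gives the stated formulas. If $c<1$, continuity gives $F(R)=0$, so $\omu(R)=0$ by \eqref{tail}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{barabasi} A.-L. Barab\'asi, R. Albert, Emergence of scaling in random networks, Science 286 (1999).
\bibitem{baron} J. W. Baron, Eigenvalue spectra and stability of directed complex networks, arXiv:2206.13436.
\bibitem{berger} N. Berger, C. Borgs, J. Chayes, A. Saberi, Asymptotic behavior and distributional limits of preferential attachment graphs, Ann. Probab. 42 (2014).
\bibitem{bhamidi} S. Bhamidi, S. N. Evans, A. Sen, Spectra of large random trees, J. Theoret. Probab. 25 (2012).
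\bibitem{chayes} B. Bollob\'as, C. Borgs, J. Chayes, O. Riordan, Directed scale-free graphs, Proc. SODA 2003.
\bibitem{bjr} B. Bollob\'as, S. Janson, O. Riordan, The phase transition in the uniformly grown random graph has infinite order, Random Structures Algorithms 26 (2005).
\bibitem{bordenave} C. Bordenave, Spectrum of random graphs, in: Advanced Topics in Random Matrices, Panoramas et Synth\`eses 53, Soc. Math. France, 2017.
\bibitem{bcc} C. Bordenave, P. Caputo, D. Chafa\"\i, Spectrum of non-Hermitian heavy tailed random matrices, arXiv:1006.1713.
\bibitem{around} C. Bordenave, D. Chafa\"\i, Around the circular law, Probab. Surv. 9 (2012).
\bibitem{coste} S. Coste, Y. Zhu, The spectral edge of sparse directed Erd\H os--R\'enyi graphs, arXiv:2609.18369.
\bibitem{faloutsos} M. Faloutsos, P. Faloutsos, C. Faloutsos, On power-law relationships of the Internet topology, Proc. SIGCOMM 1999.
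\bibitem{flaxman} A. Flaxman, A. Frieze, T. Fenner, High degree vertices and eigenvalues in the preferential attachment graph, Internet Math. 2 (2005).
\bibitem{godsil} C. D. Godsil, I. Gutman, On the matching polynomial of a graph, in: Algebraic Methods in Graph Theory, North-Holland, 1981.
\bibitem{grechnikov} E. A. Grechnikov, The degree distribution and the number of edges between nodes of given degrees in directed scale-free graphs, arXiv preprint, August 2014.
\bibitem{haagerup} U. Haagerup, H. Schultz, Brown measures of unbounded operators affiliated with a finite von Neumann algebra, Math. Scand. 100 (2007).
\bibitem{han} Y. Han, Z. Song, A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices, arXiv:2611.25547.
\bibitem{hazra} R. S. Hazra, G. Passuello, Spectrum of directed inhomogeneous random graphs, arXiv:2607.08696.
\bibitem{he} Y. He, J. Huang, The oriented Kesten--McKay law for random regular digraphs, arXiv:2609.05297.
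\bibitem{kleitman} D. J. Kleitman, On a lemma of Littlewood and Offord on the distributions of linear combinations of vectors, Adv. Math. 5 (1970).
\bibitem{luck} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, Geom. Funct. Anal. 4 (1994).
\bibitem{metz} F. L. Metz, I. Neri, T. Rogers, Spectral theory of sparse non-Hermitian random matrices, arXiv:1811.10416.
\bibitem{mihail} M. Mihail, C. Papadimitriou, On the eigenvalue power law, Proc. RANDOM 2002.
\bibitem{vu} D. Montealegre, V. Vu, Spectrum of complex networks, arXiv:1809.05469.
\bibitem{riordan} O. Riordan, The small giant component in scale-free random graphs, Combin. Probab. Comput. 14 (2005).
\bibitem{sss} A. Sah, J. Sahasrabudhe, M. Sawhney, The limiting spectral law for sparse iid matrices, arXiv:2310.17635.
\end{thebibliography}
\end{document}
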